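# Equivalence of the dynamic and static points of view for a driven tracer in the symmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tagged particle is pulled by a constant force through the symmetric simple exclusion process on $\mathbb Z^d$. For every $d\ge2$, every force and every density, we prove that the configuration seen from this particle has a stationary law equivalent to the Bernoulli measure. We also prove convergence to this law in total variation, at rate $t^{-(d-1)/4+o(1)}$. In dimension one, no absolutely continuous stationary law exists.

## 1. Introduction

### 1.1. Background

Let $\mathcal U=\{\pm e_1,\dots,\pm e_d\}$ and $\mathbb Z^d_*=\mathbb Z^d\setminus\{0\}$. Particles occupy the sites of $\mathbb Z^d$, at most one per site. Each tries to jump to each neighboring site at rate one, and succeeds if that site is empty. One particle, the *tracer*, instead tries to jump by $e\in\mathcal U$ at rate $q(e)>0$. Write
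$$q(e)=\bar q(e)e^{\lambda\cdot e},\qquad \bar q(e)=\bar q(-e).$$
The vector $\lambda\in\mathbb R^d$ is the force. We always assume $\lambda\neq0$.

Let $X_t$ be the position of the tracer, with $X_0=0$. Let $\omega_t\in\Omega=\{0,1\}^{\mathbb Z^d_*}$ be the configuration seen from it. Define a bijection $\pi_e$ of $\mathbb Z^d_*$ by $\pi_e(y)=y-e$ for $y\ne e$ and $\pi_e(e)=-e$, and put $\theta_e\omega=\omega\circ\pi_e^{-1}$. Then $\omega_t$ is a Markov process with generator
$$\mathcal Lg(\omega)=\sum_b\big[g(\omega^b)-g(\omega)\big]+\sum_{e\in\mathcal U}q(e)(1-\omega(e))\big[g(\theta_e\omega)-g(\omega)\big].$$
Here $b$ runs over the edges of $\mathbb Z^d_*$, and $\omega^b$ is obtained by exchanging the values at the ends of $b$.

Fix $\rho\in(0,1)$. Let $P$ be the Bernoulli$(\rho)$ product measure on $\Omega$, with expectation $E$. The *quenched* law $P_\omega$ is the law of the process started from $\omega$. The *annealed* law is $\mathbb P=\int P_\omega\,dP(\omega)$, with expectation $\mathbb E$. We write $\mu\mathfrak R_t$ for the law of $\omega_t$ when $\omega_0$ has law $\mu$.

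### 1.2. The environment viewed from the tracer

**Definition 1.1.** A probability measure $Q$ on $\Omega$ is a *steady state* if $Q\mathfrak R_t=Q$ for all $t\ge0$. The static and dynamic points of view are *equivalent* if some steady state is equivalent to $P$.

Without a force, $P$ itself is reversible, and the theory of Kipnis and Varadhan [11] applies. With a force, $P$ is not invariant. Steady states exist by compactness, but their almost sure properties need not hold for the process started from $P$. Equivalence removes this obstruction, as in Kozlov's work [13] on static environments.

### 1.3. Main goal

We determine the dimensions in which the two points of view are equivalent. The tracer displaces the particles it meets, and the exclusion process conserves mass and has no spectral gap. The tracer therefore leaves a wake, which is predicted to decay only polynomially; see the review [4]. The question is whether this infinite wake, with all of its correlations, makes the steady state singular.

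### 1.4. Known results

For $d=1$, Landim, Olla and Volchan [14] proved that $X_t$ is of order $\sqrt t$. Ayyer [3] computed the steady state on a finite ring. For $d\ge3$, Loulakis [15] proved the Einstein relation and a density property for certain steady states. This is the closest earlier work on our model. Wang [17] reviews the subject and treats one-dimensional variants.

For dynamic environments with a spectral gap, steady states were studied perturbatively by Komorowski and Olla [12] and by Avena, Blondel and Faggionato [1]. Gantert, Guo and Nagel [9] studied them for biased walks among random conductances.

For ballistic walks in static i.i.d. environments, Bolthausen and Sznitman [6] proved equivalence for $d\ge4$ at low disorder. Berger, Cohen and Rosenthal [5] removed the low disorder assumption, and Peretz [16] treated $d=2,3$. In these three works the walk does not change its environment.

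To our knowledge, absolute continuity for the driven tracer has not been established in any dimension, even for a small force.

### 1.5. Main results

Let $\|\mu-\mu'\|$ denote total variation distance.

**Theorem 1.2.** *Let $d\ge2$. There is exactly one steady state $Q$ that is absolutely continuous with respect to $P$, and it is equivalent to $P$.*

**Theorem 1.3.** *Let $d\ge2$. For every $\varepsilon>0$ there is $C<\infty$ such that*
$$\|P\mathfrak R_t-Q\|\le Ct^{-(d-1)/4+\varepsilon},\qquad t\ge1.$$
*Moreover, $\|\mu\mathfrak R_t-Q\|\to0$ for every probability measure $\mu\ll P$.*

These distances concern the entire infinite configuration. We do not prove that the exponent is optimal.

### 1.6. Remarks about dimension one

The assumption $d\ge2$ is necessary.

**Proposition 1.4.** *For $d=1$, no steady state is absolutely continuous with respect to $P$.*

*Proof.* Suppose $Q\ll P$ is a steady state. Label the particles in order, giving the tracer label $0$. Let $\alpha_i$ be the $Q$-probability that there is an empty site between particles $i$ and $i+1$. Particle $i\ne0$ has mean velocity $\alpha_i-\alpha_{i-1}$, and the tracer has mean velocity $q(1)\alpha_0-q(-1)\alpha_{-1}$.

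The gaps are stationary and have integrable increments, so all these velocities are equal. They vanish because $(\alpha_i)$ is bounded. Under $P$ the gaps are i.i.d., so $Q\ll P$ gives $\alpha_i\to1-\rho$ as $|i|\to\infty$. Hence $\alpha_0=\alpha_{-1}=1-\rho$ and $q(1)=q(-1)$, contrary to $\lambda\ne0$. ∎

From now on, $d\ge2$.

### 1.7. Structure of the paper and general remarks

The plan comes from Berger, Cohen and Rosenthal [5]. They compare quenched and annealed laws on large boxes, using a martingale, derivative estimates and the intersections of two walks in a common environment. They then pass through a sequence of scales with summable errors, and use ellipticity at the final, bounded scale.

Section 2 contains the martingale estimate. Section 3 applies the descent through scales of [5, Section 5] to the density around the tracer. Section 4 uses ellipticity to show that the tracer forgets its past. These sections are preparatory.

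Sections 5–7 deal with the wake, which has no counterpart in [5]. Suppose that each occupation value read by the tracer were written into the medium only after the tracer had forgotten it. The medium would then remain exactly Bernoulli. Section 5 sets up this delayed process, which differs from the true one by a short displacement of each value. Section 6 bounds the effect of one displacement, and Section 7 adds up these effects. Section 8 sums over scales and proves both theorems.

Constants $c,C$ may change between occurrences and may depend on $d,q,\rho$ and $\varepsilon$. Constants in exponents of the scale $\ell$, introduced in Section 5, depend only on $d$. Scales are always taken sufficiently large.

## 2. Notation and other preliminary results

Let $|\cdot|$ be the supremum norm, and let $B_r=\{y\in\mathbb Z^d:|y|\le r\}$. The *height* of $y$ is $h(y)=\lambda\cdot y/\|\lambda\|_2$. As in [5], $N^{-\xi(1)}$ stands for a quantity that is $O(N^{-k})$ for every $k$.

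Let $H_t$ be the kernel of the walk on $\mathbb Z^d$ that crosses each edge at rate one. For $t\ge1$ and $e\in\mathcal U$, we have the standard estimates
$$\|H_t\|_\infty\le Ct^{-d/2},\quad \|H_t(\cdot+e)-H_t\|_\infty\le Ct^{-(d+1)/2},\quad \|H_t(\cdot+e)-H_t\|_2^2\le Ct^{-1-d/2}.\tag{2.1}$$
Also, $H_t(y)\ge ct^{-d/2}$ for $|y|\le\sqrt t$, and $\sum_{|y|>t^{2/3}}H_t(y)=t^{-\xi(1)}$.

The Hellinger distance is defined by $\mathfrak h(\mu,\mu')^2=\int(\sqrt{d\mu}-\sqrt{d\mu'})^2$. It is a metric, and
$$\|\mu-\mu'\|\le\mathfrak h(\mu,\mu')\le\sqrt{2\|\mu-\mu'\|}.$$
Its square is jointly convex, is subadditive over product measures, and does not increase under projections.

### 2.1. Cards and clocks

Give each edge of $\mathbb Z^d_*$ an independent rate-one Poisson clock on $\mathbb R$. Give each $e\in\mathcal U$ an independent clock of rate $q(e)$, whose rings are called *attempts*. Each attempt carries an independent Bernoulli$(\rho)$ *mark*. The clocks and marks form the *noise*, whose law we also denote by $\mathbb P$.

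The process $\mathcal X^u$ starts at time $u$, with $X^u_u=0$ and a face-down card on every site of $\mathbb Z^d_*$. It evolves as follows.

- When an edge rings, its two cards are exchanged.
- At an attempt in direction $e$, the card at $e$ is *tested*. If it is face down, it is turned face up and takes the mark as its color. In that case the mark is *used*.
- If the tested card has color $0$, then $X^u$ increases by $e$ and all cards are moved by $\pi_e$.

Let $A^u_t$ be the set of sites of the face-up cards. The *field* at time $t$ is obtained by giving independent Bernoulli$(\rho)$ colors to the face-down cards. Sampling a color at its first test is equivalent to sampling it at the start. Thus $X^0$ and the field at time $t$ have the annealed law of $X$ and $\omega_t$. The law $P_\omega$ is obtained by starting with all cards face up, colored by $\omega$.

The *absolute position* of a card is its site plus the position of the tracer. While the card is not adjacent to the tracer, its absolute position moves as the walk with kernel $H_t$.

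### 2.2. A martingale estimate

**Lemma 2.1.** *Start the card process at time $0$, with any set of face-up cards. Let $\chi_t$ be the indicator of the absolute positions of a family of cards, with $\chi_0$ deterministic. Cards may be added to the family in an adapted way, at locally finitely many times $t_j$ and absolute positions $x_j$. For $s\ge1$, $t\ge0$ and $x\in\mathbb Z^d$, the inequality*
$$\Big|H_s*\chi_t(x)-H_{s+t}*\chi_0(x)-\sum_{t_j\le t}H_{s+t-t_j}(x-x_j)\Big|\le s^{-1/8}$$
*fails with probability at most $Ce^{-s^{1/8}}$.*

*Proof.* Put $\phi_r(y)=H_{s+t-r}(x-y)$ and
$$G_r=\sum_y\phi_r(y)\chi_r(y)-\sum_{t_j\le r}\phi_{t_j}(x_j).$$
If all edges of $\mathbb Z^d$ exchanged cards at rate one, $G$ would be a martingale. Only the $2d$ edges at the tracer behave differently. By (2.1), the drift of $G$ is therefore at most $C(s+t-r)^{-3/2}$ in absolute value. Its integral is at most $Cs^{-1/2}$.

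The martingale part has jumps bounded by $Cs^{-3/2}$. Its predictable quadratic variation is at most $C\int_s^\infty r^{-1-d/2}dr\le C/s$. The exponential martingale shows that $\exp(\pm s^{1/4}(G_t-G_0))$ has bounded expectation. Markov's inequality completes the proof. ∎

## 3. From large boxes to finite boxes

This section shows that there is often an empty site at bounded distance from the tracer, and deduces a lower bound on its displacement.

**Proposition 3.1.** *There is $M<\infty$ such that*
$$\mathbb P\big(\operatorname{Leb}\{t\le T:\omega_t\equiv1\text{ on }B_M\setminus\{0\}\}\ge T/2\big)=T^{-\xi(1)}.$$

We compare the density on one scale with the density on the square of that scale at an earlier time. The errors are summable, so the comparison can be iterated down to a fixed scale.

*Proof.* Set $\omega(0)=0$ and $b_s(\omega)=\max_{|y|\le s^2}|H_s*\omega(y)-\rho|$. Apply Lemma 2.1 to the cards of color $1$, with a union bound over $x\in B_{s^4}$. Since $|X_{s^2-s}|\le s^3$ except with probability $s^{-\xi(1)}$,
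$$\sup_\omega P_\omega\big(b_s(\omega_{s^2-s})>b_{s^2}(\omega)+s^{-1/8}\big)=s^{-\xi(1)}.\tag{3.1}$$
The same lemma, Hoeffding's inequality for $H_{s+t}*\omega_0$, and a union bound over $B_{s^6}$ give
$$\sup_{t\le s^4}\mathbb P\big(b_s(\omega_t)>2s^{-1/8}\big)=s^{-\xi(1)}.\tag{3.2}$$

Let $s_k=M^{2^k}$. Choose $M$ so large that:

- the probability in (3.1) is at most $1/(8s)$ for $s\ge M$;
- $\sum_k s_k^{-1}\le1/8$;
- $b_M(\omega)\le2\sum_ks_k^{-1/8}$ forces an empty site in $B_M\setminus\{0\}$.

Choose $n$ with $T^{1/4}<s_n\le T^{1/2}$. For $k<n$, let $I_k$ be the set of $t\in[s_{k+1}-s_k,T]$ such that
$$b_{s_k}(\omega_t)>b_{s_{k+1}}(\omega_{t-(s_{k+1}-s_k)})+s_k^{-1/8}.$$
Along a progression of spacing $s_{k+1}$, each time belongs to $I_k$ with conditional probability at most $1/(8s_k)$, given the history up to the preceding time. The progression has at most $2T/s_{k+1}$ points in $[0,T]$. Averaging over its initial point and using Jensen's inequality, we obtain
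$$\mathbb E\exp\Big(\frac{\operatorname{Leb}(I_k)}{s_{k+1}}\Big)\le\exp\Big(\frac{T}{2s_ks_{k+1}}\Big).$$
Since $s_ks_{k+1}\le T^{3/4}$, it follows that $\operatorname{Leb}(I_k)\le T/s_k$ except with probability $e^{-T^{1/4}/2}$.

Let $I_n=\{t\le T:b_{s_n}(\omega_t)>2s_n^{-1/8}\}$. By (3.2), $\operatorname{Leb}(I_n)\le T/8$ except with probability $T^{-\xi(1)}$.

Suppose that $t\in[s_n,T]$ and $t-(s_k-s_0)\notin I_k$ for every $k\le n$. Telescoping gives $b_M(\omega_t)\le2\sum_ks_k^{-1/8}$. The remaining times have measure at most $s_n+T/4<T/2$. ∎

**Proposition 3.2.** *There is $w>0$ such that*
$$\mathbb P\big(h(X_t)<wt\text{ for some }t\ge T\big)=T^{-\xi(1)}.$$

*Proof.* The map $\theta_e$ preserves $P$ and sends $\{\omega(e)=0\}$ onto $\{\omega(-e)=0\}$. For bounded $V$, consider the Feynman–Kac semigroup
$$g\mapsto E_\omega\Big[e^{-\lambda\cdot X_t+\int_0^tV(\omega_s)ds}g(\omega_t)\Big]$$
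on $L^2(P)$. Its generator is the exchange part of $\mathcal L$ plus a bounded symmetric operator. The quadratic form of this generator is $E[Vg^2]-\mathcal H(g)$, where
$$\mathcal H(g)=\tfrac12\sum_bE\big[(g(\omega^b)-g)^2\big]+\tfrac12\sum_e\bar q(e)E\Big[(1-\omega(e))\big(e^{\lambda\cdot e/2}g-e^{-\lambda\cdot e/2}g\circ\theta_e\big)^2\Big].$$

Put $m(y)=E[g^2(1-\omega(y))]^{1/2}$. For neighbors $y,y'\in\mathbb Z^d_*$ and $e\in\mathcal U$, the triangle inequality gives
$$|m(y)-m(y')|\le C\mathcal H(g)^{1/2},\qquad \big|e^{\lambda\cdot e/2}m(e)-e^{-\lambda\cdot e/2}m(-e)\big|\le C\mathcal H(g)^{1/2}.$$
Choose $e$ with $\lambda\cdot e\ne0$. Since $\mathbb Z^d_*$ is connected, the first inequality also bounds $|m(e)-m(-e)|$. The second then gives $m(e)\le C\mathcal H(g)^{1/2}$, and hence $\sum_{y\in B_M\setminus\{0\}}m(y)^2\le C\mathcal H(g)$.

The semigroup is therefore a contraction when $V$ is a small constant $\kappa>0$ times the indicator that $B_M\setminus\{0\}$ contains an empty site. Apply it to $g=1$. Proposition 3.1 yields
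$$\mathbb P(\lambda\cdot X_T\le\kappa T/4)\le e^{-\kappa T/4}+T^{-\xi(1)}.$$
Sum over integer times, and use a Poisson bound for the attempts between consecutive integers. ∎

## 4. Cut times

Here we show that processes started at different times soon make the same moves.

For integers $u<s$, call $s$ a *cut time* of $\mathcal X^u$ if no card that is face up at time $s$ is adjacent to the tracer at any time $t\ge s$. After such a time, $\mathcal X^u$ and $\mathcal X^s$ use the same marks, make the same jumps, and have the same cut times. Let $\tau(u)$ be the first cut time of $\mathcal X^u$. Call $s$ *universal* if it is a cut time for every integer $u<s$.

**Proposition 4.1.** *The probability that $(0,T]$ contains no universal cut time is $T^{-\xi(1)}$.*

Renewal arguments of this kind appear in [2, 10] for walks that do not affect the exclusion process. We measure the influence of old cards by an exponential weight, as in the study of fronts in [7].

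Put $\psi=\sum_e(e^{\alpha h(e)}-1)$, which is $O(\alpha^2)$. Fix $\alpha\in(0,1)$ with $\psi\le\alpha w/4$, and define
$$W(A)=\sum_{y\in A}e^{\alpha h(y)},\qquad A\subset\mathbb Z^d_*.$$

**Lemma 4.2.** *Let $\sigma$ be the first time at which a card of $\mathcal X^0$ starting in $A$ is adjacent to the tracer. There is $\delta>0$ such that, uniformly over $W(A)\le\delta$,*
$$\mathbb P(\sigma=\infty)\ge1/2,\qquad\mathbb P(k<\sigma<\infty)=k^{-\xi(1)}.$$

*Proof.* Let $W_t$ be the weight of the sites occupied by these cards. The process
$$N_t=e^{\alpha h(X_t)-\psi t}W_t,\tag{4.1}$$
stopped at $\sigma$, is a nonnegative martingale. On $\{\sigma<\infty\}$ we have $N_\sigma\ge e^{\alpha h(X_\sigma)-\psi\sigma-\alpha}$.

By Proposition 3.2, there is $R$ such that $h(X_t)\ge wt-R$ for all $t$, with probability at least $3/4$. Thus $\mathbb P(\sigma<\infty)\le1/4+\delta e^{\alpha(R+1)}$, which is at most $1/2$ for small $\delta$. In the same way,
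$$\mathbb P(k<\sigma<\infty)\le k^{-\xi(1)}+Ce^{-\alpha wk/2}.\qquad∎$$

**Lemma 4.3.** *For every $K$ there is $c_K>0$ with the following property. If $W(A)\le K$ and $r\in[1,2]$, then with probability at least $c_K$:*

1. *$\mathcal X^0$ tests no card starting in $A$ during $(0,r]$;*
2. *at time $r$, the cards starting in $A$ and the face-up cards have total weight at most $\delta$.*

*Proof.* Fix $e\in\mathcal U$ with $h(e)>0$. Choose $j\ge2$ with $e^{\alpha jh(e)}>K$, so that $je\notin A$. Any transposition of two sites of $\mathbb Z^d_*$ is a finite product of edge exchanges. For large $n$, prescribe these moves:

- Transpose $je$ and $e$, and make an attempt in direction $e$ with mark $0$.
- Repeat $n-1$ times: transpose $-e$ and $e$, and make an attempt in direction $e$.
- Exchange $-ie$ and $-(i+1)e$, successively for $i=1,\dots,n-1$.

Require that these be the only attempts in $(0,r]$, and the only rings on edges touching the sites involved. This event has positive probability, uniformly in $A$ and $r$.

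On it the tracer moves by $ne$. Only the card from $je$ is tested, and it ends at $-ne$. The prescribed moves raise the absolute height of any other card by at most $j$. The remaining clocks move each card at rate at most $2d$. The conditional expectation of the weight in (2) is therefore at most $(1+CKe^{\alpha j})e^{-\alpha nh(e)}$. Choose $n$ so that this is at most $\delta/2$, and apply Markov's inequality. ∎

**Lemma 4.4.** $\mathbb P(\tau(0)>T)=T^{-\xi(1)}$.

*Proof.* Write $W_t=W(A^0_t)$ and $Z_t=e^{\alpha h(X_t)}(1+W_t)$. Thus $Z_t$ is the sum of $e^{\alpha h}$ over the absolute positions of the tracer and the face-up cards.

Cards not adjacent to the tracer contribute at most $\psi Z_t$ to the drift of $Z_t$. All other contributions are at most $C_1e^{\alpha h(X_t)}$. Hence
$$Z_t\exp\Big(-\psi t-C_1\int_0^t\frac{ds}{1+W_s}\Big)$$
is a supermartingale starting from $1$.

Choose $K$ with $2C_1/K\le\alpha w/4$. If $h(X_T)\ge wT$ and $\operatorname{Leb}\{t\le T:W_t\le K\}\le T/K$, the supermartingale is at least $e^{\alpha wT/2}$ at time $T$. Therefore, except with probability $T^{-\xi(1)}$,
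$$\operatorname{Leb}\{t\le T:W_t\le K\}>T/K.\tag{4.2}$$

Let $R_1=0$ and $R_{j+1}=\inf\{t\ge R_j+\sqrt T+2:W_t\le K\}$. Under (4.2), $R_j\le T$ for all $j\le\sqrt T/(2K)$.

Put $n_j=\lceil R_j\rceil+1$. Call trial $j$ successful if $W_{n_j}\le\delta$ and no card that is face up at time $n_j$ is adjacent to the tracer during $[n_j,n_j+\sqrt T]$. The outcome is known by time $R_{j+1}$. By Lemmas 4.2 and 4.3, each trial succeeds with conditional probability at least $c_K/2$. By Lemma 4.2, the probability that it succeeds and $n_j$ is not a cut time is $T^{-\xi(1)}$. Thus $\mathbb P(\tau(0)>T+2)=T^{-\xi(1)}$. ∎

*Proof of Proposition 4.1.* We first show that $U=\bigcup_{j\ge1}A^{-j}_0$ has finite weight almost surely.

Let $V_j$ be the weight at time $0$ of the cards tested by $\mathcal X^{-j}$ before $\min(\tau(-j),0)$. Decomposing each process at its successive cut times gives $W(U)\le\sum_jV_j$.

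The drift of $1+W(A^0_t)$ is at most a constant times its value, so $\mathbb EW(A^0_n)\le e^{Cn}$. Starting (4.1) at time $-j+n$, we get for $1\le n\le\sqrt j$
$$\mathbb E\Big[V_j\,e^{\alpha h(X^{-j+n}_0)-\psi(j-n)};\ \tau(-j)=-j+n\Big]\le e^{Cn}.$$
Proposition 3.2 and Lemma 4.4 now give $\mathbb P(V_j>e^{-\alpha wj/4})=j^{-\xi(1)}$. Hence $W(U)<\infty$ almost surely.

The set $U$ depends only on the noise up to time $0$. Choose $K$ with $\mathbb P(W(U)\le K)>0$. Apply Lemma 4.3 to $U$ with $r=1$, and then Lemma 4.2 from time $1$. This shows that $1$ is universal with positive probability. By stationarity, every integer is universal with the same probability $c_0>0$.

We next approximate universality by a local event. Let $G_s^k$ be the event that, for every integer $u\in[s-k,s)$, no card that is face up at time $s$ in $\mathcal X^u$ is adjacent to the tracer during $[s,s+k]$. This event depends only on the noise in $(s-k,s+k]$, and has probability at least $c_0$.

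By Lemma 4.4 and a sum over $u$, except with probability $k^{-\xi(1)}$,
$$u<s<\tau(u)\quad\text{implies}\quad u\ge s-k\ \text{ and }\ \tau(u)\le s+k.\tag{4.3}$$
Suppose that $s$ is not a cut time of some $\mathcal X^u$. Replace $u$ by the last cut time of that process before $s$, if there is one. Then $u<s<\tau(u)$. But (4.3) and $G_s^k$ would make $s$ a cut time of $\mathcal X^u$. Hence these two events together imply that $s$ is universal.

Take $k=\lfloor\sqrt T\rfloor$, and use the independent events $G_s^k$ with $s\in2k\mathbb Z\cap(0,T]$. ∎

## 5. A local model and its ghost cards

This section describes the tracer using only nearby noise. It also selects the cards on which the marks will be written after a delay.

Fix $\varepsilon\in(0,1/100)$, a large integer $S$, and an integer $u\in[-3S,-S]$. Put
$$\ell=\lceil S^\varepsilon\rceil,\qquad L=\ell^9.$$
*Negligible* means $S^{-\xi(1)}$, uniformly in $u$. We study $\mathcal X^u$ on $[u,S]$ and write $X=X^u$. Its attempts occur at times $t_1<t_2<\cdots$ and have marks $c_1,c_2,\dots$.

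Since $d\ge2$, we can choose $\ell^4$ sites $y_k\in B_L$ with $|h(y_k)|\le1$, at distance at least $\ell^4$ from each other and from $0$. Extend the sequence $(y_k)$ periodically. If $t_i\le0$, the *ghost card* of attempt $i$ is the card at $y_i$ at time $t_i+2\ell$.

### 5.1. Typical trajectories

**Lemma 5.1.** *Outside a negligible event, the following hold for all $u\le s\le t\le S$.*

1. *There are at most $C(t-s)+\ell$ attempts in $[s,t]$, and $h(X_t-X_s)\ge w(t-s)-\ell$.*
2. *Every card that visits $B_L$ changes its absolute position by at most $\ell\sqrt{1+t-s}$ between times $s$ and $t$. In particular, if $t-s\ge\ell^3$, the height of its site decreases by at least $w(t-s)/2$.*
3. *The ghost cards are distinct, and none of them is tested.*

*Moreover, for each fixed $t\in[u,S]$, the following holds outside a negligible event, uniformly in $t$.*

4. *Every box of radius $\ell^2$ contains two cards that, up to time $t$, have been neither tested nor selected as ghosts.*

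*Proof.* By Proposition 4.1, we may assume that every subinterval of $[u,S+\ell]$ of length $\sqrt\ell$ contains a universal cut time.

(1) The first assertion is a Poisson estimate. By Proposition 3.2 and a union bound, we may assume that $h(X^n_t)\ge w(t-n)-\ell/2$ for all integers $n\in[u,S]$ and all $t\ge n$. Take $n$ to be the last cut time before $s$, or $u$ if there is none. We may also assume that fewer than $\ell/2$ attempts occur in any interval of length $\sqrt\ell$. The second assertion follows.

(2) A card adjacent to the tracer is tested at rate at least $\min q$. Once tested, it is never adjacent after the next cut time. Its total time adjacent to the tracer is thus at most $2\sqrt\ell$, except with negligible probability.

Its absolute position is a martingale with bounded jumps and bounded jump rate, plus a drift bounded by a constant times this adjacency time. Apply the exponential martingale inequality, with a union bound over integer times and over the cards starting in $B_{S^2}$. Poisson estimates handle noninteger times and show that no other card reaches $B_L$. The assertion about heights follows from (1).

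(3) Tests and ghost selections take place at sites with $|h|\le1$. By (2), two such events separated by time at least $\ell^3$ concern different cards. Suppose that they are closer in time, and that at least one is a ghost selection. By (1) and the choice of $(y_k)$, their sites are at distance at least $\ell^4-1$. In that time, a card moves at most $C\ell^3$ relative to the tracer.

(4) Apply Lemma 2.1 from time $u$, with $s=\ell^2$, to the family of tested and ghost cards. Each card is added at an absolute height within $1$ of that of the tracer.

Fix $x$ and a dyadic number $R\ge s/2$. Consider the additions whose age at time $t$, plus $s$, lies in $[R,2R)$. By (1), there are at most $CR$ of them, and at most $CR^{2/3}$ lie within distance $(2R)^{2/3}$ of $x$. Their contribution to the sum in Lemma 2.1 is therefore at most $CR^{-1/3}$.

Summing over $R$ and taking a union bound gives $H_s*\chi_t(x)\le1/2$ for all $x\in B_{S^2}$. A box violating (4) would give $H_s*\chi_t(x)\ge1-o(1)$ at its center. Boxes centered farther away contain no tested or ghost cards. ∎

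### 5.2. The local model

The *inner noise* consists of the attempts, their marks, and the clocks on edges with both ends in $B_L$. Let $\mathcal G$ be its $\sigma$-algebra.

For each attempt $i$, run a card process from time $\max(u,\lfloor t_i\rfloor-\ell-1)$, using only the inner noise. Record whether this run uses $c_i$, and whether its tracer jumps at time $t_i$. By construction,
$$\text{these two decisions depend only on the inner noise in }(t_i-\ell-2,\,t_i].\tag{5.1}$$

In the *local model*, all edge clocks exchange cards as before. At an attempt in direction $e$, the tracer jumps and $\pi_e$ is applied exactly when the recorded decision says so, regardless of colors. The path of the tracer is then $\mathcal G$-measurable.

Outside a negligible event, all recorded decisions agree with those of $\mathcal X^u$. Indeed, the face-up cards in each short run stay in $B_{L-1}$, by a Poisson estimate, so the omitted clocks do not affect that run. By Proposition 4.1, each run either starts at $u$ or passes a universal cut time before $t_i$. In particular, Lemma 5.1 also holds for the local model.

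A *deposit* paints the card at a specified site and time, erasing its previous color. Attempt $i$, in direction $e$, provides up to two deposits, both of color $c_i$:

- a *real deposit* $r_i$, at $e$ at time $t_i$ before any jump, if its mark is recorded as used;
- a *ghost deposit* $g_i$, at $y_i$ at time $t_i+2\ell$, if $t_i\le0$.

Let $\mathcal D$ be a $\mathcal G$-measurable family of these deposits. Give all cards Bernoulli$(\rho)$ colors at time $u$, independently of each other and of the noise. Run the local model and carry out the deposits in $\mathcal D$. We denote the resulting configuration at time $S$ by $\Phi(\mathcal D)$.

## 6. Removing or moving one deposit

Let $i$ be a $\mathcal G$-measurable index for which both $r_i$ and $g_i$ exist. On the event that the index is undefined, the distances below are set to zero. Let $\mathcal D$ be a $\mathcal G$-measurable family of deposits from other attempts.

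Let $\mathcal F$ be generated by $\mathcal G$ and the trajectories of the cards painted by $\mathcal D$, each from its time of painting. Denote by $\mu,\mu^r,\mu^g$ the conditional laws, given $\mathcal F$, of
$$\Phi(\mathcal D),\qquad\Phi(\mathcal D\cup\{r_i\}),\qquad\Phi(\mathcal D\cup\{g_i\}).$$

**Proposition 6.1.** *Uniformly in these choices,*
$$\mathbb E\|\mu^r-\mu\|\le\ell^CS^{-d/4},\qquad\mathbb E\,\mathfrak h(\mu^r,\mu^g)^2\le\ell^CS^{-1-d/2}.$$

One painted card is hard to detect if its conditional law has small $\ell^2$ norm. The square of this norm is the intersection probability of two copies of the card in a common environment. We bound it by a renewal inequality. For the difference of two nearby starting points, the derivative estimate in (2.1) gives an extra factor $S^{-1}$.

### 6.1. The conditional law of a card

We use absolute positions, and call $X_t+B_L$ *the box*. Let $\mathcal B_t$ be the set of positions of the cards painted by $\mathcal D$ up to time $t$.

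Given $\mathcal F$, the edges that neither lie inside the box nor touch $\mathcal B_t$ ring as independent rate-one Poisson processes. To see this, give every edge not inside the box two independent clocks. Use the first while the edge touches $\mathcal B_t$, and the second otherwise. The painted trajectories depend only on $\mathcal G$ and the first clocks.

Put $t_*=\lceil t_i\rceil+L^2$. By convexity, we may add all clocks up to time $t_*$ to $\mathcal F$. For $t\ge t_*$, let $\mathcal F_t$ contain these clocks, $\mathcal G$, and the painted trajectories up to time $t$.

Let $Y$ and $Y'$ be the trajectories of the cards receiving $r_i$ and $g_i$. Kill both at time $t_*$ if either belongs to $\mathcal B_{t_*}$, or if their distance exceeds $L^3$. From then on, kill each one as soon as it is in the box. Since all deposits occur in the box, a surviving card is never repainted. By Lemma 5.1, killing has negligible probability. The same holds for a visit of either card to $X_t+B_{2L}$ at a time $t\ge t_*$.

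Let $p_t,p'_t$ be the conditional subprobability laws of the surviving cards, given $\mathcal F$. They are adapted to $(\mathcal F_t)$ and vanish on $\mathcal B_t$. Both follow the same linear evolution:

- heat flow along the edges not touching $\mathcal B_t$;
- exchange of the two values when an edge touching $\mathcal B_t$ rings;
- deletion of any mass in the box.

Each of these operations contracts $\|\cdot\|_2$.

Set $T=S/4$ and $\beta=d/2-\varepsilon$. Note that $t_*+2T\le S$.

**Lemma 6.2.** *Let $t_0$ be $t_*$ or $t_*+T$. Let $v$ be an adapted solution of this evolution on $[t_0,t_0+T]$, with $|v|\le p+p'$. Then*
$$\mathbb E\|v_{t_0+T}\|_2^2\le\ell^CS^{-1-d/2}\int_0^T(1+t)^\beta\,\mathbb E\|H_t*v_{t_0}\|_2^2\,dt+S^{-\xi(1)}.$$

*Proof.* Shift time so that $t_0=0$. Let $n_t(y)$ be the number of neighbors of $y$ outside $\mathcal B_t$. Define
$$a(t)=\mathbb E\|v_t\|_2^2,\qquad a_0(t)=\mathbb E\|H_t*v_0\|_2^2,\qquad\gamma(t)=\frac1{2d}\,\mathbb E\sum_yn_t(y)v_t(y)^2.$$
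The function $a$ is nonincreasing, and $0\le\gamma\le a$.

*Step 1: a renewal inequality.* Put
$$k(r)=2d\,\|H_r(\cdot+e_1)-H_r\|_2^2=-\frac{d}{dr}H_{2r}(0).$$
This is a probability density on $[0,\infty)$. Its tail integral is $O(r^{-d/2})$, so its moment of order $\beta$ is finite.

Compute the drift of $s\mapsto\|H_{t-s}*v_s\|_2^2$. The terms linear in the changes of $v$ add up to the heat flow on all edges. They therefore cancel the derivative of $H_{t-s}$. An edge joining $y\notin\mathcal B_s$ to $\mathcal B_s$ contributes the additional quadratic term $v_s(y)^2k(t-s)/(2d)$. Deletions contribute at most a constant times the mass deleted from $p+p'$, whose expectation is negligible. Thus
$$a(t)\le a_0(t)+\int_0^tk(t-s)\big(a(s)-\gamma(s)\big)ds+S^{-\xi(1)}.\tag{6.1}$$

*Step 2: a card does not remain enclosed.* Let $\Lambda=\ell^{2d+1}$. We claim that, for $t\le T-\Lambda$,
$$a(t)\le\Lambda\int_t^{t+\Lambda}\gamma(s)\,ds+S^{-\xi(1)}.\tag{6.2}$$

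We may restrict to the $\mathcal G$-measurable event in Lemma 5.1(1). Call $y\notin\mathcal B_t$ regular if $|y-X_t|>2L$ and another card outside $\mathcal B_t$ lies within distance $\ell^2$ of $y$. The other sites contribute negligibly to $a(t)$. This follows from $|v|\le p+p'$ and Lemma 5.1, with a union bound over the integer values of $t_*$ in part (4).

For regular $y$, let $y(s)$ start at $y$ at time $t$ and move only when an edge joining it to $\mathcal B_s$ rings. Outside the box, different starting sites give different positions at every time. Let $\sigma$ be the first time at which $y(s)$ has a neighbor outside $\mathcal B_s$. Up to that time, $y(s)$ follows the card from $y$, and $v_s(y(s))=v_t(y)$, provided it avoids the box.

Outside the box, this card and the nearby unpainted card move as independent walks until they are adjacent. The lower bound on $H_{2\ell^4}$ shows that, with conditional probability at least $c\ell^{-2d}$ given $\mathcal F_t$,

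- $\sigma\le t+\ell^4$;
- both cards stay at distance greater than $3L/2$ from the tracer until time $\sigma$.

With a further probability at least $c$, the site $y(\sigma)$ and one of its neighbors both remain outside $\mathcal B_s$ throughout $[\sigma,\sigma+1]$.

On this event, put $\phi(s)=v_s(y(\sigma))$. The heat equation bounds $\phi^2+(\phi')^2$ by a constant times the sum of $n_s(z)v_s(z)^2$ over $y(\sigma)$ and its neighbors. Consequently,
$$v_t(y)^2=\phi(\sigma)^2\le2\int_\sigma^{\sigma+1}\big(\phi^2+(\phi')^2\big)ds\le C\int_\sigma^{\sigma+1}\sum_{|z-y(s)|\le1}n_s(z)v_s(z)^2\,ds.$$
Sum over regular $y$ and take expectations. At each time, every site $z$ is counted a bounded number of times. This proves (6.2).

*Step 3: solving the inequalities.* Let $\varphi(t)=(1+t/\Lambda^6)^\beta$. We have $\varphi(s+r)\le\varphi(s)\varphi(r)$. Also, the bound $(1+x)^\beta\le1+C(x^{1/2}+x^\beta)$ gives
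$$\int_0^\infty k(r)\varphi(r)\,dr\le1+C\Lambda^{-3}.$$
Let $I,I_0,J$ be the integrals over $[0,T]$ of $\varphi a,\varphi a_0,\varphi\gamma$. Multiplying (6.1) by $\varphi$ and integrating yields
$$J\le I_0+C\Lambda^{-3}I+S^{-\xi(1)}.$$
Since $a$ is nonincreasing and $\varphi$ is increasing, (6.2) gives
$$I\le C\int_0^{T-\Lambda}\varphi a\le C\Lambda^2J+S^{-\xi(1)}.$$
Hence $I\le C\Lambda^2I_0+S^{-\xi(1)}$. Finally, $I\ge c\,a(T)\,T^{1+\beta}\Lambda^{-6\beta}$ and $S^\varepsilon\le\ell$. ∎

### 6.2. Proof of Proposition 6.1

Apply Lemma 6.2 to $p$, starting at $t_*$. Since $\|H_t*p_{t_*}\|_2^2\le C(1+t)^{-d/2}$,
$$\mathbb E\|p_S\|_2^2\le\mathbb E\|p_{t_*+T}\|_2^2\le\ell^CS^{-d/2}.\tag{6.3}$$
Apply it next to $v_t=\|p_{t_*+T}\|_2\,p_t$, starting at $t_*+T$. By contraction and (6.3),
$$\mathbb E\|p_S\|_2^4\le\ell^CS^{-d}.\tag{6.4}$$
Finally, apply it to $p-p'$, starting at $t_*$. The initial value is either zero or a difference of two point masses at distance at most $L^3$. By (2.1), the square of the norm of its convolution with $H_t$ is at most $CL^6(1+t)^{-1-d/2}$. Since $\beta<d/2$,
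$$\mathbb E\|p_S-p'_S\|_2^2\le\ell^CS^{-1-d/2}.\tag{6.5}$$

Under $\mu$, the colors $\eta(y)$ of the cards outside $\mathcal B_S$ are independent Bernoulli variables. Let $\rho_1=\rho$ and $\rho_0=1-\rho$. The part of $\mu^r$ on which $Y$ survives has density
$$F=\rho_{c_i}^{-1}\sum_yp_S(y)\mathbf 1_{\{\eta(y)=c_i\}}$$
with respect to $\mu$. Define $F'$ in the same way from $p'_S$. The total missing mass $z=2-\sum_y(p_S+p'_S)(y)$ has negligible expectation.

Independence gives
$$\int|F-1|\,d\mu\le C\|p_S\|_2+z,\qquad\int(F-F')^2d\mu\le C\|p_S-p'_S\|_2^2+z^2.$$
The first bound and (6.3) prove the first assertion of the proposition.

If $z\le1/2$, the fourth moment inequality gives $\mu(F<1/4)\le C\|p_S\|_2^4$. Moreover,
$$(\sqrt F-\sqrt{F'})^2\le4(F-F')^2+\mathbf 1_{\{F<1/4\}}.$$
It follows that
$$\mathfrak h(\mu^r,\mu^g)^2\le C\big(\|p_S-p'_S\|_2^2+\|p_S\|_2^4+z\big).$$
Now use (6.4), (6.5) and $d\ge1+d/2$. ∎

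## 7. Total variation bound between two scales

We now erase the whole part of the wake created before time $0$.

Call attempt $i$ *old* if $t_i\in(u+1,-2\ell]$, *young* if $t_i>0$, and *transitional* otherwise. Let $\mathcal Y$ be the family of real deposits of young attempts, and let $\nu_S$ be the law of $\Phi(\mathcal Y)$. With these deposits, the configuration at time $0$ has law $P$, independently of the noise. By (5.1), $\nu_S$ does not depend on $u$.

To allow other initial laws, fix an event $\Gamma$ of positive probability. Assume that it depends only on finitely many clocks, and on the marks, during $(0,1]$. Let $P^\Gamma$ be the law of the field of $\mathcal X^0$ at time $1$, given $\Gamma$. For the sure event, $P^\Gamma=P\mathfrak R_1$.

**Proposition 7.1.** *For all large $S$ and all integers $n\in[2S,4S]$,*
$$\|P^\Gamma\mathfrak R_{n-1}-\nu_S\|\le\ell^CS^{-(d-1)/4}.$$

We move every old mark to its ghost card. Within a group of about $\sqrt S$ consecutive marks, we use the triangle inequality. Distant groups are conditionally independent, so their squared Hellinger distances add. This second point is essential in dimension two.

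*Proof.* Take $u=S-n$, and condition on the translate of $\Gamma$ to $(u,u+1]$. For large $S$ this event belongs to $\mathcal G$. The conditioning multiplies our probability and expectation bounds by at most $1/\mathbb P(\Gamma)$. It does not change $\nu_S$.

*Step 1: unused marks.* Let $\mathcal D_0$ consist of all real deposits, together with the ghost deposits of those old attempts that have no real deposit.

In $\mathcal X^u$, whether a mark is used is decided before the mark is read. An unused mark has no effect on the process. Therefore the unused old marks are independent Bernoulli$(\rho)$ variables, given their indices, the clocks and all other marks.

On the event in Lemma 5.1(3), the ghost cards are distinct and face down. Coloring them with these marks does not change the law of the field. The local model agrees with $\mathcal X^u$ outside a negligible event. Thus the law of $\Phi(\mathcal D_0)$ is at negligible distance from $P^\Gamma\mathfrak R_{n-1}$.

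*Step 2: transitional attempts.* Outside a negligible event, there are at most $C\ell$ transitional attempts. Remove their real deposits one at a time. By Proposition 6.1, the total variation cost is at most $\ell^CS^{-d/4}$.

*Step 3: moving the used old marks.* Partition $(u+1,-2\ell]$ into consecutive intervals $J_j$ of length $\ell^2\sqrt S$, the last possibly shorter. Group $j$ consists of the attempts in $J_j$ that have a real deposit. Define the $\mathcal G$-measurable set of absolute positions
$$\Pi_j=\big\{x:\ |h(x)-h(X_t)|\le3\ell\sqrt S\text{ for some }t\in J_j+[0,2\ell]\big\}.$$

Restrict to the $\mathcal G$-measurable event in Lemma 5.1(1). There are at most $C\sqrt S$ groups, each of size at most $C\ell^2\sqrt S$. If $|j-j'|\ge2$, then $\Pi_j$ and $\Pi_{j'}$ are at distance greater than $2$. By Lemma 5.1(2), the real and ghost cards of group $j$ stay in $\Pi_j$ after their deposit times, except with negligible probability.

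We first replace real deposits by ghost deposits in all even groups. Condition on $\mathcal G$ and on the trajectories of all deposits that remain unchanged in this round. For the moment, discard any deposit of an even group $j$ whose trajectory leaves $\Pi_j$. This changes each of the conditional laws below by a distance with negligible expectation.

Until they leave their sets $\Pi_j$, different even groups use disjoint sets of clocks. By the observation at the start of Section 6.1, they are conditionally independent. The unpainted colors are independent as well. Hence, both before and after the replacement, the conditional law of the configuration is a product over the even sets $\Pi_j$ and their common complement. The factor on the complement is unchanged.

Let $\mathfrak h_j$ be the Hellinger distance between the two factors on $\Pi_j$. Replace the deposits of group $j$ one at a time. For each replacement, convexity allows us to condition also on the trajectories of the other deposits in the group. Proposition 6.1 then applies. The triangle inequality and Cauchy–Schwarz give
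$$\mathbb E\,\mathfrak h_j^2\le(C\ell^2\sqrt S)^2\,\ell^CS^{-1-d/2}+S^{-\xi(1)}\le\ell^CS^{-d/2}.$$
By subadditivity over products, the total variation cost of this round is at most
$$\Big(\sum_j\mathbb E\,\mathfrak h_j^2\Big)^{1/2}+S^{-\xi(1)}\le\ell^CS^{-(d-1)/4}.$$

Repeat the argument for the odd groups. The resulting family $\mathcal D_1$ consists of $\mathcal Y$ and the ghost deposits of all old attempts.

*Step 4: the ghost deposits have no effect.* We show that $\Phi(\mathcal D_1)$ has law exactly $\nu_S$.

Condition on all clocks and on all marks that are not old. Renumber the old attempts $1,\dots,N$ in chronological order. The times and sites of their ghost deposits are now fixed. We claim that, immediately after the $i$th ghost deposit, the configuration seen from the tracer has law $P$ and is independent of $(c_{i+1},\dots,c_N)$.

For $i=0$, meaning time $u$, this holds by construction. Suppose that it holds for $i<N$. By (5.1), the permutations between this time and the next ghost deposit depend only on $c_{i+1},\dots,c_N$. This is the purpose of the delay $2\ell$.

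Every permutation preserves $P$. Thus, just before the next deposit, the configuration still has law $P$ and is independent of these marks. Overwriting a fixed site with the independent Bernoulli variable $c_{i+1}$ again gives law $P$, independently of $c_{i+2},\dots,c_N$. This proves the claim.

The last ghost deposit occurs by time $0$. By (5.1), neither the later permutations nor the young deposits depend on any old mark. Hence $\Phi(\mathcal D_1)$ and $\Phi(\mathcal Y)$ have the same law. Adding the errors from Steps 1–3 proves the proposition. ∎

## 8. Proof of Theorems 1.2 and 1.3

### 8.1. Existence of the limit

Apply Proposition 7.1 with $\Gamma$ equal to the sure event. For integers $n,n'\in[2S,4S]$,
$$\|P\mathfrak R_n-P\mathfrak R_{n'}\|\le S^{-(d-1)/4+C\varepsilon},$$
where $C$ depends only on $d$. For small $\varepsilon$, these bounds are summable along $S=2^k$. Therefore $P\mathfrak R_n$ converges in total variation to a probability measure $Q$, and $Q\mathfrak R_1=Q$. After renaming $\varepsilon$,
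$$\|P\mathfrak R_n-Q\|\le Cn^{-(d-1)/4+\varepsilon}.\tag{8.1}$$

Only finitely many cards are face up at any given time. Thus $P\mathfrak R_t$ is a mixture of measures obtained by conditioning $P$ on finitely many coordinates. It follows that $P\mathfrak R_t\ll P$, and so $Q\ll P$. It also follows that $\mu\mathfrak R_t\ll P$ whenever $\mu\ll P$.

### 8.2. Equivalence, uniqueness and invariance

The argument here is of the type used by Kozlov [13]. Let $f\,dP$ be a nonzero finite measure that is invariant under $\mathfrak R_1$. Let $\mathfrak S_t$ be the semigroup of the exchange part of $\mathcal L$, which is self-adjoint on $L^2(P)$. Considering the event that no attempt occurs in $[0,1]$, we obtain
$$f\ge e^{-\sum_eq(e)}\,\mathfrak S_1f.$$

For $A=\{f=0\}$, this gives $E[f\,\mathfrak S_1\mathbf 1_A]=0$. Hence $\mathfrak S_1\mathbf 1_A$ vanishes outside $A$, and
$$E[\mathbf 1_A\,\mathfrak S_1\mathbf 1_A]=P(A).$$
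By the spectral theorem, $\mathbf 1_A$ has zero Dirichlet form. It is therefore invariant under every edge exchange. Since $\mathbb Z^d_*$ is connected, it is invariant under every finite permutation. The Hewitt–Savage zero–one law gives $P(A)\in\{0,1\}$, and $f\not\equiv0$ forces $P(A)=0$.

Thus every such invariant measure is equivalent to $P$. In particular, $Q$ is equivalent to $P$.

Let $Q'\ll P$ be another probability measure invariant under $\mathfrak R_1$. The positive and negative parts of $Q-Q'$ are also invariant, since each is dominated by its image and has the same mass. If they were nonzero, both would be equivalent to $P$, although they are mutually singular. Hence $Q'=Q$.

Taking $Q'=Q\mathfrak R_t$ shows that $Q$ is a steady state. This proves Theorem 1.2. ∎

### 8.3. Convergence

Markov kernels contract total variation, so (8.1) extends to all real $t\ge1$.

Now let $\mu$ be $P$ conditioned on prescribed values at finitely many sites. Then $\mu=P^\Gamma$ for a suitable event $\Gamma$. To construct it, bring face-down cards to $e_1$ one at a time and test them with the required marks. Then move them to the prescribed sites by transpositions. Require exactly this sequence of moves during $(0,1]$, with no other attempts and no other rings touching the finitely many sites involved.

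Apply Proposition 7.1 both to $\Gamma$ and to the sure event. Together with (8.1), this gives $\|\mu\mathfrak R_t-Q\|\to0$.

Every probability measure absolutely continuous with respect to $P$ is a total variation limit of finite mixtures of such measures $\mu$. Contraction completes the proof of Theorem 1.3. ∎
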